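\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{\textbf{qed}}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}\newcommand{\cE}{\mathcal E}
\newcommand{\bF}{\mathbb F}\newcommand{\bB}{\mathbb B}\newcommand{\bT}{\mathbb T}
\newcommand{\sM}{\mathsf M}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\Ab}{\overline{\mathcal A}}\newcommand{\Gb}{\overline{\mathcal G}}

\begin{document}
\title{Existence of Quantum Yang--Mills Theory in $2+1$ Dimensions}
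\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wilson's lattice gauge theory in three dimensions is studied for an arbitrary compact, connected and simply connected structure group and an arbitrary coupling. Both cutoffs are removed: first the lattice spacing and then, along a subsequence, the volume. The limiting Schwinger functions of the action density are reflection positive, obey the linear growth condition and are invariant under the full Euclidean group. Hence they define a non-constant Wightman field on $(2+1)$-dimensional Minkowski space. Rotation invariance is obtained without any assumption on the infrared behaviour. Neither the uniqueness of the vacuum nor a mass gap is claimed.

Moreover, the averaged parallel transports converge to a measure on a projective limit of lattice connections, and almost every gauge orbit is of generic type.
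\end{abstract}

\section{Introduction}

The functional integral approach to a gauge theory asks for a measure on the space of connections whose correlation functions define a relativistic quantum theory. Generalized connections were designed to carry such measures \cite{AL}. They form a compact projective limit of lattice gauge theories, and their gauge orbits are well understood: Fleischhack \cite{F} identified the type of an orbit with the conjugacy class of the centralizer of its holonomy group. These results are kinematical. The question behind them is whether the Yang--Mills dynamics itself exists. In two dimensions it does \cite{Le}. We consider three dimensions, the first case with local degrees of freedom.

Here the abelian theory was constructed by Gross \cite{Gr}, and the abelian Higgs model by King \cite{K}. For non-abelian groups the closest result is Ba\l aban's theorem on ultraviolet stability \cite{B2}, which bounds the effective densities uniformly in the lattice spacing. More recently, the Langevin dynamics \cite{CCHS} and a state space \cite{CC} have been constructed on the three-torus. The construction of the theory itself is listed as open in \cite{JW,Ch,DN}. For comparison, the Osterwalder--Schrader axioms have recently been announced for the two-dimensional $O(3)$ model \cite{O3}. A four-dimensional construction is claimed in \cite{FS}. We use neither of these two papers.

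Our goal is the theory on all of $\R^3$, with the properties needed for the passage to Minkowski space. The proof has three parts.

The first part (Sections \ref{s:large}--\ref{s:tori}) supplies the ultraviolet input. We follow Ba\l aban \cite{B1,B2} in averaging the connection over blocks, and Benfatto et al.\ \cite{BG} in using perturbation theory of finite order on each scale. The remainders are discarded in total variation. We need three consequences: the limit on a flat torus does not depend on the orientation of the lattice, the fields can be replaced by bounded functions to any polynomial accuracy, and the free energy of a very small torus is at most logarithmic in its size.

In the second part (Section \ref{s:vol}) we pass from small tori to arbitrarily large ones. The tools are the chessboard estimate \cite{FILS} and, in the spirit of Guerra \cite{Gu}, the convexity of the free energy in each side length.

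The third part (Section \ref{s:rot}) concerns rotations. A torus is not rotation invariant, and without a mass gap a large torus might be remembered in the limit. We exclude this by regarding a long rectangular torus as a slightly twisted torus in a rotated frame. The response to the twist is estimated by an inequality of Mazur's type \cite{Ma}. The resulting bound is only borderline, but it improves itself when applied to elongated observables. Differently oriented lattices have been compared in order to prove rotation invariance before, by different means, for planar percolation models \cite{DKKMO}.

\medskip
Throughout, $G\neq\{1\}$ is a compact, connected and simply connected group of unitary matrices, and $\beta>0$ is arbitrary. We put $W(u):=\beta\operatorname{Re}\operatorname{tr}(1-u)$ and norm the Lie algebra $\mathfrak g$ such that $W(e^X)=\frac12|X|^2+O(|X|^4)$. The distance from $u$ to $1$ is $|u|$. The positive constants $C,c,\alpha$ may change from line to line. They may depend on all parameters that have been declared fixed, but never on the lattice spacing or the torus.

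\section{Gauge Theory on the Lattice}

In this section we introduce the actions and the block maps, and we state the main theorem.

\subsection{Lattices and Actions}

The directions are numbered $0,1,2$. Let $\Gamma_0:=\Z^3$, and let $\Gamma_k$ arise from $\Gamma_{k-1}$ by halving the spacing in direction $k\bmod3$. We call $k$ the \textbf{level}. The finest level in use is $n$. In the last step, from $n-1$ to $n$, we also allow any one spacing to be divided by a fixed integer $b\geq2$. All spacings of $\Gamma_k$ are comparable to $a_k:=2^{-k/3}$. Distances between objects of level $k$ are counted in lattice steps, in the maximum norm.

A connection $U$ assigns an element of $G$ to each link, and $U_\gamma$ is its holonomy along $\gamma$. The letter $p$ denotes plaquettes. Connections on a torus $\R^3/\Lambda$ are regarded as periodic connections, and $dU$ is their Haar measure.

\begin{definition}
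Fix $R_0$ and $C_0$. A \textbf{bare action} is a function
\[S=a_n^{-1}\sum_\gamma\sigma_\gamma W(U_\gamma).\]
Here $\gamma$ runs, modulo $\Lambda$, over the closed paths in $\Gamma_n$ with at most $R_0$ links. The weights $\sigma_\gamma\in[0,C_0]$ are periodic and satisfy, for all $U$ and $p$,
\begin{equation}\label{coer}
|U_p|^2\leq C_0\sum_{\operatorname{dist}(\gamma,p)\leq R_0}\sigma_\gamma W(U_\gamma).
\end{equation}
We write $\cZ:=\int e^{-S}dU$ and $\ev{\cdot}$ for the corresponding expectation. For a continuous function $f$ on the torus we put
\[S(f):=a_n^{-1}\sum_\gamma f(x_\gamma)\sigma_\gamma W(U_\gamma),\qquad \cO(f):=S(f)-\ev{S(f)},\]
where $x_\gamma$ is a point within $R_0$ steps of $\gamma$.
\end{definition}

For translation invariant weights the \textbf{classical limit} of $S$ is $\frac12\int\sM(F)\,dx$. Here $\sM(F)$ is the value of $a_n^{-1}\sum\sigma_\gamma|F(\gamma)|^2$ per unit volume for a constant two-form $F$, and $F(\gamma)$ is the flux through $\gamma$. A \textbf{Wilson action} contains only plaquettes, with weights depending only on their direction, and $x_p$ is the centre of $p$. Every rectangular lattice in Euclidean space carries exactly one Wilson action with classical limit $\frac12\int|F|^2$. On $2^{-j}\Z^3$ it is $2^j\sum_pW(U_p)$.

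An \textbf{observable} is a formal real linear combination of products $\cO(f_1)\cdots\cO(f_m)$, where the $f_i\in C_c^\infty(\R^3)$ in each product have disjoint supports. On a torus the $f_i$ are periodized. Translations $\tau_x$, rotations and the reflections $\theta_\mu:x_\mu\mapsto-x_\mu$ act on the $f_i$.

The \textbf{comb} at a vertex $x$ is the tree that reaches every vertex from $x$ by moving first in direction $0$, then $1$, then $2$. In the comb gauge its links are trivial. A link at distance $r$ from $x$ is then an ordered product of at most $2r$ plaquette holonomies or their inverses.

\subsection{Generalized Connections}

Suppose that $\Gamma_k$ refines $\Gamma_{k-1}$ by the factor $b$ in direction $\mu$. The \textbf{block} of $y\in\Gamma_{k-1}$ is the row of $b$ vertices starting at $y$. By a gauge transform that is trivial on $\Gamma_{k-1}$ we make all links inside the blocks trivial. Two blocks adjacent in direction $\mu$ are joined by one link, whose value we take as the coarse link $V$. Two blocks adjacent in another direction are joined by links $U_0,\dots,U_{b-1}$, and we put
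\begin{equation}\label{block}
z_i:=\operatorname{Log}(U_iU_{i-1}^{-1}),\qquad V:=\exp\Bigl(\sum_{i=1}^{b-1}\frac{b-i}{b}\,z_i\Bigr)U_0 .
\end{equation}
Here $\operatorname{Log}:G\to\mathfrak g$ is smooth, equivariant under conjugation, and equal to the logarithm near $1$. The $z_i$ belong to the plaquettes between these links, which we call \textbf{inner}.

The map $\pi:U\mapsto V$ is continuous and gauge covariant. Under $dU$, the links inside the blocks, the elements $U_iU_{i-1}^{-1}$ and the links of $V$ are independent and Haar distributed.

\begin{definition}
$\Ab$ is the projective limit, with respect to the maps $\pi$, of the spaces of all connections on the $\Gamma_k$. The group $\Gb$ of all maps $\bigcup_k\Gamma_k\to G$ acts on $\Ab$.
\end{definition}

In contrast to \cite{AL,F}, the projections average instead of restricting. Holonomies along single paths are expected to be too singular in three dimensions \cite{CC}.

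\subsection{The Main Theorem}

Let ${}^0\mathcal S(\R^{3m})$ consist of the Schwartz functions that vanish to infinite order whenever two points coincide, and let $|\cdot|_r$ be the Schwartz norm of order $r$. For distributions $\mathfrak S_m$ on these spaces, with $\mathfrak S_0=1$, consider the following axioms.
\begin{itemize}\itemsep0pt
\item[(E0$'$)] $|\mathfrak S_m(F)|\leq C(m!)^C|F|_{Cm}$ with $C$ independent of $m$.
\item[(E1)] Invariance under translations and rotations.
\item[(E2)] Reflection positivity with respect to $\theta_0$.
\item[(E3)] Symmetry under permutations.
\end{itemize}
By the theorem of Osterwalder and Schrader \cite{OS}, such $\mathfrak S_m$ are the Schwinger functions of a field that satisfies all Wightman axioms, except possibly the uniqueness of the vacuum.

\begin{theorem}\label{main}
Consider the Wilson action on $2^{-j}\Z^3$ on the torus with sides $L^4,L,L$, where $L$ is a power of two.
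\begin{enumerate}
\item The expectation of every observable converges for $j\to\infty$. Every sequence $L\to\infty$ has a subsequence along which all these limits converge.
\item Every family of functionals $\mathfrak S_m(f_1\otimes\dots\otimes f_m):=\lim_L\lim_j\ev{\cO(f_1)\cdots\cO(f_m)}$ obtained in this way satisfies \textup{(E0$'$), (E1), (E2)} and \textup{(E3)}.
\item The resulting Wightman field is not constant. For $f_1,f_2\geq0$ with disjoint supports and $f^\lambda:=f(\cdot/\lambda)$ we have
\begin{equation}\label{short}
\liminf_{\lambda\to0}\mathfrak S_2(f_1^\lambda\otimes f_2^\lambda)\geq\frac{3\dim G}{16\pi^2}\iint\frac{f_1(x)f_2(y)}{|x-y|^6}\,dx\,dy .
\end{equation}
\item Along a further subsequence the laws of the block fields converge to a probability measure on $\Ab$. For almost every generalized connection the holonomy centralizer on all sufficiently fine levels, and hence the stabilizer in $\Gb$, is the centre of $G$.
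\end{enumerate}
\end{theorem}

\section{Large Fields}\label{s:large}

We first show that, with high probability, the curvature is small everywhere at once. The reason is that any field can be screened in a layer of thickness $T$ at a cost of $T^{-3}$ per area. Extension arguments of this kind are familiar from harmonic maps \cite{HL}. We write $E(D):=\sum_{p\subseteq D}|U_p|^2$.

\subsection{Filling a Cube}

\begin{lemma}\label{fill}
Fix $\eta_0$. If a connection on the surface of a lattice cube of side $s$ satisfies $|U_p|\leq\eta s^{-2}$ with $\eta\leq\eta_0$, then it has an extension to the cube with $|U_p|\leq C\eta s^{-2}$.
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Every $3\eta$-Lipschitz map from the boundary of the unit square to $G$ has a $C\eta$-Lipschitz extension. For small $\eta$ use a chart. Otherwise the map is, by Arzel\`a--Ascoli, uniformly close to one of finitely many smooth loops. Each of these bounds a smooth disc because $G$ is simply connected, and we interpolate along short geodesics.

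\item Take a comb gauge on the bottom face and make the vertical links of the side faces trivial. All links of these five faces then have size at most $2\eta/s$. Let $g$ transform the top face into its own comb gauge. On the rim $g$ is $3\eta/s$-Lipschitz. Extend it from the rim to a $C\eta/s$-Lipschitz map $\tilde g$, and apply $g$ followed by $\tilde g^{-1}$. Now $U=e^A$ on the whole surface with $|A|\leq C\eta/s$. For bounded $A$ we have $\bigl||U_p|-|(dA)_p|\bigr|\leq C\max|A|^2$. Hence
\[\|A\|:=s\max|A|+s^2\max|dA|\leq C\eta,\]
and it suffices to extend $A$ with a bound on this norm.

\item Let $\mathcal L_\mu A$ vanish on links of direction $\mu$, and on the other links let it interpolate linearly between the two faces normal to $\mu$. Then $\|\mathcal L_\mu A\|\leq C\|A\|$. Subtract $\mathcal L_0A$ from $A$, and treat the remainder in the same way with $\mathcal L_1$ and then $\mathcal L_2$. Each step makes the remainder zero on one more pair of faces. So the sum of the three subtracted cochains extends $A$. \qedhere
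\end{enumerate}
\end{proof}

\begin{lemma}\label{screen}
Let $T$ be a power of two and $D$ a lattice cube whose side $R\geq4T$ is a multiple of $T$. Every connection on $\partial D$ has an extension with
\[E(D)\leq C\bigl(T\,E(\partial D)+R^2T^{-3}\bigr).\]
\end{lemma}

\begin{proof}
Divide $D$ into cubes of side $T$, and repeatedly bisect those of side $>1$ that touch $\partial D$. Cubes that touch each other then differ in size by a factor of at most two. We regard the decomposition as a cell complex whose faces and edges are the minimal ones. The \emph{layer} is the set of points within distance $T$ of $\partial D$.

Assign to each vertex of the complex in the layer a nearest vertex of $\partial D$. For an edge of length $s$ in the layer, join the two assigned vertices by a path in $\partial D$ of length at most $Cs$ with boundedly many straight pieces. Give the edge the holonomy of this path. Links of $\partial D$ keep their values, and edges not contained in the layer are trivial.

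Let $g_f$ be the holonomy around a face $f$ of side $s$. If $f$ lies in the layer, $g_f$ is the holonomy of a loop in $\partial D$ with boundedly many straight pieces. Such a loop is a product of boundedly many conjugates of simple loops, each bounding a disc of diameter at most $Cs$ in $\partial D$. By the triangle and Cauchy--Schwarz inequalities,
\[|g_f|^2\leq Cs^2\sum_{p\subseteq\partial D,\ \operatorname{dist}(p,f)\leq Cs}|U_p|^2 .\]
There are $O(R^2/T^2)$ further faces that meet the layer, all of side $T$. All other faces have $g_f=1$.

Write $g_f=e^X$ with $|X|=|g_f|$, and fill $f$ such that all its plaquette holonomies are conjugate to $e^{X/s^2}$. This is possible because connections on $\partial f$ with the same holonomy are gauge equivalent. Finally fill each cube by Lemma \ref{fill}, with $\eta=4\max_f|g_f|\leq4\operatorname{diam}G$. A cube of side $s$ contributes at most $C\eta^2/s$. Summation over $s=1,2,4,\dots,T$ gives the claim.
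\end{proof}

\subsection{Concentration}

Let $N$ be the length, in lattice steps, of the shortest period of the torus on level $k$. We fix $q_0\geq3$ and always assume:
\begin{itemize}
\item[(T)] The torus has at most $a_k^{-q_0}$ vertices. Either $N\geq a_k^{-1/3}$, or $N\geq4$ and there are at most $100N^3$ vertices.
\end{itemize}
Let $E_x$ be the sum of $W(U_p)$ over the plaquettes within distance $2k^2$ of $x$.

\begin{proposition}\label{conc}
Let $a=a_k$ and $\Phi=\sum_{x\in\Gamma_k/\Lambda}\Phi_x$. Suppose that $\Phi_x$ depends only on links within distance $3k^2$ of $x$, that $\Phi$ is $a^{-1}$-Lipschitz in each link, and that for some fixed $R_1$
\begin{equation}\label{hyp}
-a^{1/12}E_x\leq\Phi_x\leq CE_x,\qquad c|U_p|^2\leq\sum_{|x-p|\leq R_1}(\Phi_x+a^{1/12}E_x).
\end{equation}
Then, for large $k$, the normalized measure $e^{-\Phi/a}dU$ gives probability at least $1-e^{-k^2/3}$ to the event $\max_p|U_p|\leq a^{1/9}$.
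\end{proposition}

\begin{proof}
Fix all links outside a set $D$ of links. On a product of balls of radius $a^2$ around a minimizer we have $\Phi\leq\min\Phi+a|D|$. So the conditional probability of $\Phi>\min\Phi+k^2a|D|$ is at most $(Ce^{-k^2}a^{-2\dim G})^{|D|}\leq e^{-k^2/2}$. There are only polynomially many cubes. We may therefore assume that $U$ minimizes $\Phi$ up to $k^2a|D|$ whenever $D$ is the interior of an embedded cube or the whole torus.

Let $T$ be a power of two comparable to $a^{-1/4}$, and let $e(r)$ be the energy $E$ of the cube of radius $r$ around a given vertex. For a multiple $r\geq4T$ of $T$ put $\Delta:=e(r+3T)-e(r-3T)$. The translates of the cube of radius $r$ by $(t,t,t)$, $0\leq t<T$, have surfaces without common plaquettes. So one of them has $E(\partial D)\leq\Delta/T$. Compare $U$ with the extension from Lemma \ref{screen}. By \eqref{hyp},
\[c\,e(r-3T)-k^Ca^{1/12}e(r+3T)\leq k^C(\Delta+r^2T^{-3}+ar^3).\]
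Filling the hole \cite{Wi}, we get
\[e(r-3T)\leq(1-k^{-C})\,e(r+3T)+r^2T^{-3}+ar^3 .\]
After $k^{C+2}$ iterations this gives $e(T)\leq k^{C'}(T^{-1}+aT^3)\leq a^{2/9}$.

If the cubes needed here do not fit into the torus, then by (T) it has at most $k^Ca^{-3/4}$ vertices. By \eqref{hyp} the total energy is at most $C\Phi$. Comparison with the trivial connection gives the same bound.
\end{proof}

\section{The Linearized Theory}

Next we study the minimizer of the quadratic part of the action for given block averages. In three dimensions $L^2$-estimates will be enough.

Fix a number $m$ of sources $f_i$ with $|f_i|\leq1$, and put $h:=\sum s_if_i$ with complex $|s_i|<\frac1{2m}$. From now on the weights $\sigma_\gamma$ include the factor $1+h(x_\gamma)$. A sequence of actions with $n\to\infty$ is called \textbf{convergent} if the weights without this factor are translation invariant, their forms $\sM$ converge, and the sources either converge uniformly or have supports shrinking to finitely many points of the torus. In the latter case the limit of $h$ is $0$.

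We identify a two-cochain of level $k$ with the two-form that is constant on each cell and has the given fluxes through the three plaquettes at the lowest corner. Its squared $L^2$-norm is comparable to $a_k^{-1}\sum|F_p|^2$. For a form $F$ on $\R^3$ let $(Q_kF)(c)$ be the average of $\int_{c+u}F$ over all $u$ in the cell of $\Gamma_k$ at the origin. Then $Q_k=Q_{n,k}Q_n$, where $Q_{n,k}$ is the analogous average of cochains over $u\in\Gamma_n$. These maps commute with $d$. The linearization of \eqref{block} is $Q_{k,k-1}$.

There is a right inverse $I_k$ of $Q_k$ that has range $O(a_k)$ and commutes with $d$. In one dimension, choose a smooth $\Upsilon$ that vanishes left of $-1$, equals $1$ right of $1$, and has $\int_{-1}^0\Upsilon=0$ and $\int_0^1\Upsilon=1$. Map the indicator of $\{0,1,2,\dots\}$ to $\Upsilon$ and its coboundary to $d\Upsilon$. Then take tensor products and rescale. On two-forms $Q_k$ and $I_k$ are uniformly bounded.

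Span the loops $\gamma$ by surfaces, in a translation invariant way, and put
\[\mathfrak s(F,F'):=a_n^{-1}\sum_\gamma\sigma_\gamma F(\gamma)\cdot F'(\gamma),\qquad\cK_{n,k}:=\{F\in\ell^2\mid dF=0,\ Q_{n,k}F=0\}.\]
The sum extends over the infinite lattice. The operator $\mathsf s$ of this form is bounded and has finite range. Its real part is coercive on closed cochains by \eqref{coer}. Along a convergent sequence it tends strongly to $(1+h)\sM$, as one checks on smooth forms. The same holds for the part belonging to a fixed cell.

\begin{lemma}\label{lin}
There are operators $H_k$ from two-cochains of level $k$ to those of level $n$ with the following properties.
\begin{enumerate}
\item For closed $F$, the cochain $H_kF$ is the unique closed one with $Q_{n,k}H_kF=F$ and $\mathfrak s(H_kF,\cK_{n,k})=0$. In particular, $H_k=H_jH_{j,k}$ on closed cochains, where $H_{j,k}:=Q_{n,j}H_k$.
\item If $1_y$ is the indicator of a cell of $\Gamma_k$, then $\|1_yH_k1_{y'}\|\leq Ce^{-\alpha|y-y'|}$. A change of the weights beyond distance $r$ from $y$ changes this operator by at most $Ce^{-\alpha(r+|y-y'|)}$.
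\item $H_k$ is holomorphic in $s$. Along a convergent sequence it tends strongly to an operator that depends only on $(1+h)\sM$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the orthogonal projection $P=P_{n,k}$ onto $\cK_{n,k}$ decays exponentially. The method is that of \cite{KY}. Let $F\in\cK_{n,k}$. Then $I_nF$ is closed and $Q_kI_nF=0$. The latter means that each component of $I_nF$ is orthogonal to a partition of unity of scale $a_k$. By Poincar\'e's inequality, $|\int I_nF\cdot\psi|\leq Ca_k\|F\|\|\nabla\psi\|$ for all test forms $\psi$. Hence $I_nF=dA$ with $\|A\|\leq Ca_k\|F\|$. With a smooth partition of unity $\chi_y$ of scale $a_k$ put
\[F_y:=Q_n(1-I_kQ_k)\,d(\chi_yA).\]
These elements of $\cK_{n,k}$ are supported within a bounded distance of $y$. They satisfy $\sum F_y=F$ and $\sum\|F_y\|^2\leq C\|F\|^2$. Let $P_y$ project onto the elements of $\cK_{n,k}$ supported within that distance. By Cauchy--Schwarz, $c\leq\sum P_y\leq C$ on $\cK_{n,k}$. So the operators $(1-c'\sum P_y)^r$, which have range $O(r)$, converge geometrically to $1-P$.

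Now put $\mathsf g:=(P\mathsf sP+1-P)^{-1}P$ and $H_k:=(1-\mathsf g\mathsf s)Q_nI_k$. This gives the first assertion. The operator being inverted is coercive, and conjugation by $e^{\alpha|\cdot-y|}$ changes it only slightly for small $\alpha$. So $\mathsf g$ decays exponentially \cite{CT}. For two systems of weights we have $H_k-H_k'=-\mathsf g(\mathsf s-\mathsf s')H_k'$. This proves the second assertion.

For the third one it remains to see that $P_{n,k}$ converges strongly. Let $\cK_{\infty,k}$ be the space of closed $L^2$-forms annihilated by $Q_k$. Each of its elements $F$ is the limit of $Q_nF\in\cK_{n,k}$. Conversely, a weak limit of elements $F_n\in\cK_{n,k}$ is also the weak limit of $I_nF_n\in\cK_{\infty,k}$. Hence $P_{n,k}$ tends to the projection $P_{\infty,k}$ onto $\cK_{\infty,k}$.
\end{proof}

Linearizing \eqref{block}, we obtain a one-cochain $A(B,z)$ of level $k$ from a coarse one-cochain $B$ and the variables $z$. A closed two-cochain is determined by its block average and its values on the inner plaquettes. Thus $Dz:=dA(0,z)$ is an isomorphism onto $\cK_{k,k-1}$. If $\Theta F$ denotes the restriction of $H_{k,k-1}F$ to the inner plaquettes, then
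\begin{equation}\label{shift}
dA(B,\Theta dB+\zeta)=H_{k,k-1}dB+D\zeta .
\end{equation}

\section{Effective Actions}

We now define the effective actions as formal power series on the infinite lattice. Gauge invariance is built in by taking curvatures as variables. This will make all non-quadratic terms contract.

\subsection{Formal Definition}

\begin{definition}
Consider a family of homogeneous polynomials $X_x$, indexed by the vertices or plaquettes $x$ of level $k$, in $\mathfrak g$-valued variables on links or plaquettes. It is called \textbf{admissible} if the following holds uniformly in $k$, $n$ and the weights.
\begin{enumerate}\itemsep0pt
\item The coefficient of a monomial containing a variable at distance $r$ from $x$ is at most $Ce^{-\alpha r}$. Constant terms are bounded.
\item A change of the weights beyond distance $r$ from $x$ changes the coefficients by at most $Ce^{-\alpha r}$.
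\item The coefficients are holomorphic in $s$. For fixed $k$ they converge along convergent sequences, and the limits depend only on $(1+h)\sM$.
\end{enumerate}
A formal series in these variables and in a further variable $a$ is admissible if each homogeneous part of the coefficient of each power of $a$ is.
\end{definition}

Admissibility is preserved by products, by substitution of admissible series without constant term, by forming gradients $\sum_x\partial_iX_x$, and by contraction with admissible kernels. In each case the new coefficients are absolutely convergent sums of products of exponentially decaying factors that link all points to $x$.

Let $\bF_x(U)$ be the family of the logarithms of the plaquette holonomies in the comb gauge at $x$. A gauge transform changes it by a single conjugation, and $\bF_x(e^A)=dA+O(A^2)$. Conversely, the logarithms of the links in this gauge are given by a series $\bB_x(F)$ in $F=\bF_x(U)$. The linear part $\Pi_x$ of $d\bB_x$ is a projection onto the closed cochains. The homogeneous parts of $\bF_x$ and $\bB_x$ grow only polynomially with the distance from $x$. So their substitution into $X_x$ preserves admissibility as well.

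We shall define conjugation invariant series
\[\phi_{k,x}(a,F)=\sum_{\ell\geq0,\ d\geq2}a^\ell\phi_{k,x}^{\ell,d}(F),\qquad\deg\phi_{k,x}^{\ell,d}=d,\]
by downward induction on $k$, such that
\begin{equation}\label{quad}
\phi_{k,x}^{0,2}(F)=\frac{a_k}{2a_n}\sum_{\gamma\text{ based in the cell }x}\sigma_\gamma\,(H_k\Pi_xF)(\gamma)^2 .
\end{equation}
For $k=n$ take the Taylor series of $\sum_{\gamma\text{ based at }x}\sigma_\gamma W(U_\gamma)$ with $U=\exp\bB_x(F)$.

For the step from $k$ to $k-1$ we use variables $B$ on the coarse links and $\zeta_i$ on the inner plaquettes. Each $i$ is attached to the block $y$ at which its two parallel links in \eqref{block} start. Let $U(B,\zeta)$ be the connection with
\begin{equation}\label{param}
V=e^B,\qquad z_i=(\Theta\bF_y(V))_i+\zeta_i .
\end{equation}
We give $B$ and $F$ the \textbf{order} $2$, the $\zeta_i$ the order $3$, and $a$ the order $6$. Let $\jmath$ be the Haar density in exponential coordinates, with $\jmath(0)=1$. Put
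\begin{equation}\label{uv}
\begin{split}
u_y&:=\sum_{x\text{ in the block }y}\phi_{k,x}(a,\bF_x(U))-a\sum_{i\text{ at }y}\log\jmath(z_i),\\
v_i&:=\zeta_i\cdot\int_0^1\sum_y(\partial_iu_y)(a,B,\lambda\zeta)\,d\lambda-\tfrac12|\zeta_i|^2 ,
\end{split}
\end{equation}
where $\partial_i=\partial/\partial\zeta_i$. By \eqref{shift}, \eqref{quad} and Lemma \ref{lin}, the gradient has no term that is just linear in $B$. So
\[\sum_y\partial_iu_y=(K\zeta)_i+J_i,\qquad\zeta\cdot K\zeta=a_k\,\mathfrak s(H_kD\zeta,H_kD\zeta),\]
where each term of $J_i$ contains $a$ or is at least quadratic in $(B,\zeta)$. Thus $J_i$ has order at least $4$.

The kernel $K$ is admissible. Its real part is coercive, because $H_kD\bar\zeta-\overline{H_kD\zeta}$ lies in $\cK_{n,k}$. For $0\leq t\leq1$ put $K_t:=1-t+tK$. Then $K_t^{-1}$ is admissible too, by the argument used for $\mathsf g$.

For $X$ homogeneous of degree $r\geq1$ in $\zeta$ we define
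\[\mathcal N_tX:=\frac1r\sum_{i,j}K_t^{-1}(i,j)\,\bigl(a\,\partial_i\cdot\partial_jX-t\,J_j\cdot\partial_iX\bigr),\]
and $\mathcal N_tX:=X$ for $r=0$. This is Gaussian integration by parts. The first term preserves the order and lowers the degree in $\zeta$, and the second term raises the order. Hence the iterates $\mathcal N_t^rX$ become stationary in each order. Their limit $[\![X]\!]_t$ does not contain $\zeta$. Finally we put
\begin{equation}\label{rg}
\begin{split}
\psi_y(a,B)&:=u_y(a,B,0)+\sum_{i\text{ at }y}\int_0^1[\![v_i]\!]_t\,dt,\qquad\varepsilon_{k,y}(a):=\psi_y(a,0),\\
\phi_{k-1,y}(2^{1/3}a,F)&:=2^{1/3}\bigl(\psi_y(a,\bB_y(F))-\varepsilon_{k,y}(a)\bigr).
\end{split}
\end{equation}
All operations commute with conjugation. Since $\mathfrak g$ is semisimple, there are no terms of degree one in $F$. Since $v_i$ has order at least $6$, formula \eqref{quad} is reproduced.

\begin{proposition}\label{adm}
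The series $\phi_k$ and $\varepsilon_k$ are admissible.
\end{proposition}

\begin{proof}
We use induction on the order $w=6\ell+2d$. For $w=4$ apply \eqref{quad} and Lemma \ref{lin}.

Let $w>4$. A term of $\phi_k$ of order $w$ contributes to $v_i$ only in orders $\geq w+1$, and to $J_i$ only in orders $\geq w-2$. So it contributes to $[\![v_i]\!]_t$ only in orders $\geq w+1$. In order $w$ it enters \eqref{rg} only through the linearization \eqref{shift} in $u_y(a,B,0)$. Solving this linear recursion gives
\begin{equation}\label{duh}
\phi^{\ell,d}_{k,y}=X_{k,y}+\sum_{j=k+1}^n\Bigl(\frac{a_k}{a_j}\Bigr)^{1-\ell}\sum_{x\in\Gamma_j\text{ in the cell }y}X_{j,x}\circ H_{j,k}\Pi_y .
\end{equation}
Here $X_n=\phi_n^{\ell,d}$, and the other $X_j$ are built from terms of lower order. They are admissible by the induction hypothesis.

The coefficient of $F_{p_1}\cdots F_{p_d}$ in $\sum_xX_{j,x}\circ H_{j,k}$ is at most $C\sum_x\prod_iw_i(x)$, where
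\[w_i(x):=\sum_pe^{-\alpha|p-x|}\,|H_{j,k}(p,p_i)|.\]
By Lemma \ref{lin} and Young's inequality, the $\ell^2$-norm of $w_i$ on the cell $y$ is at most $C(a_j/a_k)^{1/2}e^{-\alpha|y-p_i|}$. Since $d\geq2$, the sum of the product is bounded by the product of these norms. So the $j$-th term of \eqref{duh} decays exponentially, with the prefactor
\[(a_j/a_k)^{\ell+d/2-1}\leq(a_j/a_k)^{1/2}.\]
This is summable in $j$. The same estimate applies to the difference for two systems of weights. The third condition follows by dominated convergence.
\end{proof}

\subsection{Truncation}

Fix a large integer $M$. Let $\Phi_{n,x}:=\sum_{\gamma\text{ based at }x}\sigma_\gamma W(U_\gamma)$. For $k<n$ put
\[\Phi_{k,x}:=\chi_x\,\phi^{\leq M}_{k,x}(a_k,\bF_x(U))+(1-\chi_x)E_x,\qquad\chi_x:=\chi(a_k^{-2/11}E_x).\]
Here only terms of order at most $M$ are kept, and $\bF_x(U)$ is set to zero beyond distance $k^2$ from $x$. The function $\chi$ is smooth with values in $[0,1]$, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For real $s$ we define
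\[\cZ_k:=\int e^{-\sum_x\Phi_{k,x}/a_k}\,dU,\qquad\nu_k:=\cZ_k^{-1}e^{-\sum_x\Phi_{k,x}/a_k}\,dU .\]

\begin{lemma}\label{ok}
For large $k$ the functions $\Phi_{k,x}$ satisfy the assumptions of Proposition \ref{conc}.
\end{lemma}

\begin{proof}
For $k=n$ this is \eqref{coer}. Let $k<n$. The range and the Lipschitz bound are clear. Where $\chi_x>0$, the term \eqref{quad} lies between $0$ and $CE_x$, and all other terms are $O(a_k^{1/11}E_x)$. This gives the first part of \eqref{hyp}.

For closed $F$ we have $F=Q_{n,k}H_kF$. So \eqref{coer} and \eqref{quad} yield $|F_p|^2\leq C\sum_{|x-p|\leq R_1}\phi^{0,2}_{k,x}(F)$ for a suitable $R_1$. If $\chi_x\leq\frac12$ for one of these $x$, the second part of \eqref{hyp} follows from the term $(1-\chi_x)E_x$. Otherwise let $E$ be the sum of these $E_x$, and write $U=e^A$ in the comb gauge at $p$ up to distance $\frac32k^2$. Then $\bF_x(U)=dA+O(k^CE)$ within distance $k^2$ of $x$. We apply the inequality to $F=dA$. The errors are at most $k^Ca_k^{1/11}E$.
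\end{proof}

\section{Comparison of Consecutive Levels}

The formal computation is now compared with the actual integral. The errors need not be followed through the later steps, because $\pi$ does not increase total variation distances.

\begin{proposition}\label{step}
Let $q$ be given. If $M$ and then $k$ are large enough, then
\[\|\pi_*\nu_k-\nu_{k-1}\|+\bigl|\log\cZ_k-\log\cZ_{k-1}+\cE_k\bigr|\leq C\bigl(a_k^q+|\Gamma_k/\Lambda|\,e^{-\alpha N}\bigr).\]
Here $\cE_k:=\sum_{y\in\Gamma_{k-1}/\Lambda}\bigl(c_k+a_k^{-1}\varepsilon^{\leq M}_{k,y}(a_k)\bigr)$, and $c_k$ depends neither on the weights nor on the torus.
\end{proposition}

\begin{proof}
Put $a:=a_k$ and $\epsilon:=a^{1/10}$. We write $\simeq$ for equality up to $O(a^{M/30-1})$.
\begin{enumerate}
\item \emph{Reduction to a fibre integral.}
Call $V$ small if all $|V_p|\leq\epsilon$. Define $\zeta$ by the second formula in \eqref{param}, with $\bF_y(V)$ cut off at distance $k^2$. Let $\Omega$ be the set of connections given by a small $V$ and $\max|\zeta_i|\leq\epsilon$. It contains all $U$ with $\max|U_p|\leq a^{1/9}$. On $\Omega$ we have $|U_p|\leq C\epsilon$, so all $\chi_x$ equal $1$. By Lemma \ref{ok} and Proposition \ref{conc} we may restrict $\nu_k$ to $\Omega$, and $\nu_{k-1}$ to small $V$.

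Let $\tilde u_y$ and $\tilde v_i$ be the gauge invariant functions of $(V,\zeta)$ given by \eqref{uv} with $\Phi_{k,x}$ in place of $\phi_{k,x}$. Put $\Sigma_t:=\sum_i(t\tilde v_i+\frac12|\zeta_i|^2)$, and let $\ev{\cdot}_t$ be the expectation for $e^{-\Sigma_t/a}d\zeta$ on $\{\max|\zeta_i|\leq\epsilon\}$. Differentiation in $t$ shows that the unnormalized density of $V$ is
\begin{equation}\label{fibre}
\prod_y\exp\Bigl(-c_k-a^{-1}\Bigl(\tilde u_y(V,0)+\sum_{i\text{ at }y}\int_0^1\ev{\tilde v_i}_t\,dt\Bigr)\Bigr).
\end{equation}
The constant $c_k$ comes from the normalization of the Haar measure and from the integral for $t=0$.

\item \emph{Local expansion.}
Fix $y$, lift $V$ and $\zeta$ to the infinite lattice, and pass to the comb gauge at $y$. Within distance $k^3$ of $y$ we have $V=e^B$ with $|B|\leq Ck^3\epsilon$. For a series $X$ let $[X]$ be the value of its terms of order at most $M$, with all variables beyond this distance set to zero. An admissible term of order $w$ has a value of at most $k^C\epsilon^{w/3}$. We claim that
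\begin{equation}\label{taylor}
\tilde u_y\simeq[u_y],\qquad\tilde v_i\simeq[v_i],\qquad\partial_i\Sigma_t\simeq[K_t\zeta]_i+t[J_i]\qquad\text{for }|i-y|\leq k^2 .
\end{equation}
Indeed, the left-hand sides depend on variables within distance $O(k^2)$ of $y$. They are holomorphic and bounded by $k^C$ on a polydisc of radius $k^{-C}$, so Cauchy's estimates control their Taylor remainders. Their Taylor coefficients differ from the formal ones only through the truncations. These affect the orders $\geq M-1$, or else cause errors $O(e^{-ck^2})$.

\item \emph{The boundary is not felt.}
Let $w_i:=e^{-\alpha|i-y|}$ with $\alpha$ small, and $Y:=\sum w_i|\zeta_i|^2$. By \eqref{taylor} and the coercivity of $K_t$,
\[\sum_iw_i\,\zeta_i\cdot\partial_i\Sigma_t\geq cY-k^C\epsilon^3 .\]
The vector field $Y^r\sum w_i\zeta_i\cdot\partial_i$ points out of the domain of integration. The divergence theorem therefore gives $\ev{Y^{r+1}}_t\leq C_r(a+k^C\epsilon^3)\ev{Y^r}_t$ for all $r$. Hence $|\zeta_i|>\epsilon/2$ has probability smaller than any power of $a$ for $i$ at $y$. Since $y$ is arbitrary, this holds for all $i$.

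\item \emph{Integration by parts.}
Let $X$ be an admissible polynomial at $y$, of order at most $M$ and of degree $r\geq1$ in $\zeta$. Euler's identity gives
\[[X]=\frac1r\sum_{i,j}K_t^{-1}(i,j)\,[K_t\zeta]_j\cdot[\partial_iX].\]
The terms with $|j-y|>k^2$ are negligible. In the others we insert \eqref{taylor} and integrate by parts in $\zeta_j$. By the previous step a smooth cutoff in $\zeta_j$ removes the boundary term. The derivative also acts on the other lifts of the variable $\zeta_j$. These have distance at least $N/b$ from $j$ and contribute $O(ae^{-\alpha N})$. Hence
\[\ev{[X]}_t\simeq\ev{[\mathcal N_tX]}_t+O(ae^{-\alpha N}).\]
After boundedly many iterations no $\zeta$ is left. So the inner bracket in \eqref{fibre} equals $[\psi_y]$ up to errors of the same size. Finally $B=\bB_y(\bF_y(V))$, and \eqref{rg} gives
\[[\psi_y]\simeq2^{-1/3}\,\Phi_{k-1,y}(V)+\varepsilon_{k,y}^{\leq M}(a).\]
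Summation over $y$ proves the claim for $M\geq30(q+q_0+2)$. \qedhere
\end{enumerate}
\end{proof}

\section{Gauge Theory on Flat Tori}\label{s:tori}

In this section we collect what the infrared arguments need. The effective actions will not appear afterwards.

\subsection{Approximation by Bounded Functions}

Let $\partial$ denote $\partial_{s_1}\cdots\partial_{s_m}$ at $s=0$. Thus $(-1)^m\partial\log\cZ_n$ is the joint cumulant of the $S(f_i)$.

\begin{lemma}\label{tele}
Let $m\geq0$ and $q$ be given, and suppose that $N\geq a_k^{-1/3}$. For large $M$ and $k$ we have
\begin{equation}\label{cum}
\partial\log\cZ_n=\partial\log\cZ_k-\sum_{j=k+1}^n\partial\cE_j+O(a_k^q),
\end{equation}
and the law of the block field of level $k$ differs from $\nu_k$ by $O(a_k^q)$.
\end{lemma}

\begin{proof}
By Proposition \ref{step}, the function $\log\cZ_j-\log\cZ_{j-1}+\cE_j$ is $O(a_j^{q'})$ for real $|s_i|\leq\frac1{4m}$, with $q'$ as large as we like. Its derivatives of order $m+1$ are $O(a_j^{-(q_0+1)(m+1)})$, because the coefficients of $\phi_j$ are bounded and holomorphic. Approximate $\partial$ by difference quotients of step $a_j^{q'/(m+1)}$, and sum over $j$. The second claim follows by summation as well.
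\end{proof}

By admissibility and Cauchy's estimates, $\partial\Phi_{k,x}$ and the coefficients of $\partial\varepsilon_{k,x}$ are bounded by
\begin{equation}\label{far}
C\exp\bigl(-\alpha\max_i\operatorname{dist}(x,\operatorname{supp}f_i)\bigr).
\end{equation}

\begin{corollary}\label{bdd}
In the situation of Lemma \ref{tele}, there is for each source $f$ with support of bounded diameter a gauge invariant function $Y(f)$ of the connection on $\Gamma_n$ with the following properties.
\begin{enumerate}\itemsep0pt
\item $Y(f)$ depends only on the links in an $O(k^2a_k)$-neighbourhood of $\operatorname{supp}f$ in $\R^3$, and its oscillation is at most $Ca_k^{-5}$.
\item If the supports of $f_1,\dots,f_m$ have mutual distances at least $a_k^{1/2}$ in the torus, then the means and joint cumulants of the $Y(f_i)$ differ from those of the $S(f_i)$ by $O(a_k^q)$.
\item A change of the weights outside the $1$-neighbourhood of $\operatorname{supp}f$ changes $Y(f)$ by $O(a_k^q)$. For translation invariant weights, $Y$ commutes with integer translations.
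\end{enumerate}
\end{corollary}

\begin{proof}
Put $Y(f):=\sum_{j>k}\partial\cE_j+a_k^{-1}\sum_x\partial\Phi_{k,x}$ for the single source $f$. Here $x$ runs over the vertices within $k^2$ steps of $\operatorname{supp}f$, and $\Phi_{k,x}$ is evaluated on the block field. By \eqref{far} the omitted terms are negligible, and so are all mixed derivatives of $\Phi_k$ and $\cE_j$. Now apply Lemma \ref{tele}.
\end{proof}

\subsection{Independence of the Lattice}

\begin{definition}
A \textbf{regularization} of a flat torus $\R^3/\Lambda$ consists of a lattice $\Gamma\supseteq\Lambda$, a basis of $\Gamma$ defining the links, and a translation invariant bare action on $\Gamma$ with classical limit $\frac12\int|F|^2$. On $2^{-j}\Gamma$ we take the same action multiplied by $2^j$. We put $\mathsf p(\Lambda):=\log\cZ/\vol(\R^3/\Lambda)$.
\end{definition}

\begin{proposition}\label{univ}
For $j\to\infty$ the expectations of observables converge, and so does $\mathsf p(\Lambda)-\mathsf p(\tilde\Lambda)$ for every sublattice $\tilde\Lambda\subseteq\Lambda$ of finite index. The limits do not depend on the regularization. For rectangular tori they are continuous in the side lengths. For a fixed regularization the law of each block field converges in total variation.
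\end{proposition}

\begin{proof}
Use coordinates in which $\Gamma=\Z^3$, and consider any convergent sequence of actions. For $m\geq2$ and disjoint supports, the sum in \eqref{cum} is negligible by \eqref{far}. For $m=0$ it is proportional to the volume and cancels in $\mathsf p(\Lambda)-\mathsf p(\tilde\Lambda)$. For fixed $k$, the functions $\Phi_k$ and their $s$-derivatives converge uniformly by Proposition \ref{adm}. Letting first $n$ and then $k$ tend to infinity, we see that all the limits exist and depend only on $\sM$ and the sources. This also gives the continuity.

In particular, the limits do not change if we alter the action on $\Gamma$, or if we refine $\Gamma$ by a factor $b$ along one basis vector. Next replace the basis vector $e_1$ by $e_1+e_0$. The substitution
\begin{equation}\label{shear}
U'(x,x+e_1+e_0):=U(x,x+e_1)\,U(x+e_1,x+e_1+e_0)
\end{equation}
is a local bijection that preserves the Haar measure. It turns a regularization for one basis into a regularization for the other. So the basis is irrelevant.

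By the elementary divisor theorem, these operations lead from $\Lambda$ to any $\Gamma\sup\!\mathrel{}\,\Lambda$ of finite index. Every lattice on the way has a regularization. Indeed, a positive definite form is a multiple of the standard one plus a positive combination of squares of integral linear forms, and each such linear form is the flux through some loop.
\end{proof}

\subsection{Small Tori and Short Distances}

From now on we use Wilson actions on $2^{-j}\Z^3$ with weights in a fixed compact subset of $(0,\infty)$, and $j$ is large. Any rectangular torus acquires sides that are powers of two by a rescaling of the axes with bounded factors. Let $\delta\leq\delta_0$ be a power of two, with $\delta_0$ small and fixed.

\begin{lemma}\label{small}
There is a number $\mathsf e=\mathsf e(j,\delta)$ such that $|\log\cZ-\mathsf e\vol|\leq C\log(1/\delta)$ for all rectangular tori with sides in $\{\delta,2\delta\}$.
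\end{lemma}

\begin{proof}
Apply Proposition \ref{step} down to the level $k$ with spacing $\delta/8$. The errors have a bounded sum, and the $\cE_i$ are proportional to the volume. On the last level there are boundedly many links. The function $\Phi_k$ is non-negative by \eqref{hyp}, vanishes at the trivial connection and is $a_k^{-1}$-Lipschitz. Hence $|\log\cZ_k|\leq C\log(1/a_k)$.
\end{proof}

\begin{lemma}\label{free}
Consider the continuum limit on the cubic torus of side $2\delta_0$, and let $\lambda\to0$.
\begin{enumerate}\itemsep0pt
\item The lower limit of $\ev{\cO(f_1^\lambda)\cO(f_2^\lambda)}$ is at least the right-hand side of \eqref{short}.
\item Joint cumulants of uniformly bounded sources tend to zero if the supports shrink to points and not all of these points coincide.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $k$ in \eqref{cum}. By Proposition \ref{adm}, $\partial\log\cZ_k\to0$ as $n\to\infty$ and then $\lambda\to0$. So the second claim follows from \eqref{far} by letting $k\to\infty$.

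For the first claim, \eqref{far} bounds the sum over $y$ of each coefficient of $\partial\varepsilon_{j,y}$ by $C(1+\lambda/a_j)^3e^{-c\lambda/a_j}\leq C$. Hence the terms $a_j^\ell$ with $\ell\geq2$ contribute $O(a_k)$ to \eqref{cum}. By \eqref{rg}, the term with $\ell=1$ contributes
\[\frac12\int_0^1\Tr\,(K-1)K_t^{-1}\,dt=\frac12\Tr\log K\]
to $\cE_j$, the trace being taken over one period.

Since $\partial_{s_1}H_j$ takes values in $\cK_{n,j}$, the $s_1$-derivative of this term is $\frac12\Tr f_1\mathsf g_j$. Here $\mathsf g_j$ is the inverse of the form $\mathfrak s$ on $H_j\cK_{j,j-1}$. These subspaces, for $k<j\leq n$, decompose $\cK_{n,k}$ orthogonally with respect to $\mathfrak s$. So $\sum_j\mathsf g_j=\mathsf g$. As $\mathsf s=1+h$, the total contribution to the covariance is
\[\tfrac12\Tr f_1P_{n,k}f_2P_{n,k}\geq\tfrac12\|f_1^{1/2}P_{n,k}f_2^{1/2}\|_{\rm HS}^2 .\]
The sources are $f_i^\lambda$, periodized on the left and not on the right.

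The Hilbert--Schmidt norm is lower semicontinuous under strong convergence, and $P_{n,k}\to P_{\infty,k}$. After rescaling by $\lambda\to0$, the projection $P_{\infty,k}$ tends to the projection onto all closed two-forms, because $\|F-P_{\infty,k}F\|\leq\|I_kQ_kF\|$ for closed $F$. Off the diagonal the latter projection has the kernel $(3\hat x\hat x^T-1)/(4\pi|x|^3)$. This gives \eqref{short}.
\end{proof}

\section{Bounds Uniform in the Volume}\label{s:vol}

A Wilson measure on a rectangular torus is reflection positive with respect to all lattice planes, and its transfer matrix $\bT$ in each direction is real and non-negative \cite{OSe}. Therefore $\log\cZ=\log\Tr\bT^{L_\mu}$ is convex in each side length $L_\mu$, and $\mathsf p$ is non-increasing in each side length. Let $\mathsf p_\infty:=\inf\mathsf p$, and define the \textbf{excess free energy}
\[\Xi(L_0,L_1,L_2):=\log\cZ-\mathsf p_\infty\vol\geq0 .\]

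\subsection{The Free Energy}

\begin{lemma}\label{area}
Uniformly in $j$ we have $\Xi(2\delta,2\delta,2\delta)\leq C\log(1/\delta)$, and
\[\Xi(L_0,L_1,L_2)\leq C(L_0L_1+L_1L_2+L_2L_0)\qquad\text{if all }L_\mu\geq1 .\]
For $j\to\infty$, $\Xi$ converges to a continuous function of the Euclidean side lengths that inherits the area bound. This function is convex in each $L_\mu$, and $\Xi/L_\mu$ is non-increasing.
\end{lemma}

\begin{proof}
Measure lengths in units of $\delta$ and put $\lambda:=\log\cZ-\mathsf e\vol$. By Lemma \ref{small}, $|\lambda|\leq\kappa:=C\log(1/\delta)$ on $\{1,2\}^3$. A star in place of an argument means that we divide by this argument and send it to infinity. This preserves convexity and monotonicity in the other arguments. For $L_1,L_2\in\{1,2\}$ we get successively
\begin{align*}
\lambda(*,L_1,L_2)&\geq\lambda(2,L_1,L_2)-\lambda(1,L_1,L_2)\geq-2\kappa,\\
\lambda(*,*,L_2)&\geq\lambda(*,2,L_2)-\lambda(*,1,L_2)\geq-3\kappa,\\
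\lambda(*,*,*)&\geq\lambda(*,*,2)-\lambda(*,*,1)\geq-4\kappa .
\end{align*}
Since $\Xi=\lambda-\lambda(*,*,*)\vol$, we have $\Xi\leq33\kappa$ on $\{1,2\}^3$.

Now take $\delta=\delta_0$. Convexity and $\Xi(*,*,*)=0$ give
\[\Xi(L_0,L_1,L_2)\leq\Xi(1,L_1,L_2)+L_0\,\Xi(*,1,L_2)+L_0L_1\,\Xi(*,*,1).\]
By monotonicity the right-hand side is at most $\Xi(1,1,1)(L_1L_2+L_0L_2+L_0L_1)$.

In particular, $\Xi(\Lambda)/\vol=\mathsf p(\Lambda)-\mathsf p(2^i\Lambda)+O(2^{-i})$. So $\Xi$ converges by Proposition \ref{univ}, and the limit is continuous and independent of the regularization. Side lengths with dyadic ratios fit on a common lattice, so convexity and monotonicity hold for them. They extend to all lengths by continuity.
\end{proof}

\subsection{Correlation Functions}

Divide a rectangular torus with sides at least $1$ into cubes of side $\delta$. If $X$ is a real gauge invariant function of the links in one cube, let $X^{(8)}$ be the product of its eight reflected copies on the torus of side $2\delta$.

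\begin{lemma}\label{chess}
If the $X_i$ belong to different cubes, then
\[\Bigl|\Bigl\langle\prod_iX_i\Bigr\rangle\Bigr|\leq\prod_i\delta^{-C}\,\ev{X_i^{(8)}}_{2\delta}^{1/8}.\]
\end{lemma}

\begin{proof}
By the chessboard estimate \cite{FILS}, the left-hand side is at most $\prod_i(\cZ[X_i]/\cZ)^{\delta^3/\vol}$. Here $\cZ[X]$ is the unnormalized integral of the product of the reflected copies of $X$ over all cubes. In each direction $\cZ[X]$ is the trace of a power of a non-negative operator. Using $\Tr A^r\leq(\Tr A)^r$ three times, we get
\[\cZ[X]\leq\bigl(\cZ_{2\delta}\ev{X^{(8)}}_{2\delta}\bigr)^{\vol/8\delta^3}.\]
Since $\cZ\geq e^{\mathsf p_\infty\vol}$, the claim follows from Lemma \ref{area}.
\end{proof}

\begin{proposition}\label{unif}
Let $f_1,\dots,f_m$ be continuous, with supports of diameter at most $1$ and mutual distances at least $d\in(0,1]$. On every rectangular torus with sides at least $2$,
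\[\limsup_{j\to\infty}|\ev{\cO(f_1)\cdots\cO(f_m)}|\leq\prod_i\Bigl(\frac{2m}d\Bigr)^C\|f_i\|_\infty ,\]
where $C$ is independent of $m$, $d$ and the torus.
\end{proposition}

\begin{proof}
Choose $\delta$ comparable to $d$ such that no cube meets two supports. Split each $f_i$ into at most $C(m/d)^3$ pieces with supports of diameter at most $\delta/10m$. For each choice of $m$ pieces we can shift the grid such that all of them have distance at least $\delta/10m$ from its planes.

Let $f$ be a piece, $|f|\leq1$, and $X:=S(f)-\ev{S(f)}_{2\delta}$. Corollary \ref{bdd}, applied to eight sources on the small torus with $a_k\approx c(\delta/m)^2$, gives $\ev{X^{(8)}}_{2\delta}\leq(2m/d)^C$. Now apply Lemma \ref{chess}. The case of a single factor shows that $X$ and $\cO(f)$ differ by a constant of size at most $(2m/d)^C$.
\end{proof}

We call a sequence of rectangular tori with sides $\ell_0,\ell_1,\ell_2$ \textbf{regular} if $\ell_0/L^4$, $\ell_1/L$ and $\ell_2/L$ tend to $1$ for some $L\to\infty$. By Propositions \ref{univ} and \ref{unif} and a diagonal argument, the continuum expectations of all observables converge along a subsequence. Such a limit $\omega$ is called a \textbf{limit state}. It obeys the bound of Proposition \ref{unif}. It is invariant under translations and under the $\theta_\mu$, and it is reflection positive in all three coordinate directions.

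\section{Rotation Invariance}\label{s:rot}

It remains to restore the symmetry that is broken by the shape of the torus. Let $\delta_{0\mu}$ be the generator of the rotations in the $(0,\mu)$-plane, acting on observables.

\subsection{Twisted Tori}

Consider a Wilson action on a rectangular torus with sides $L_0,L_1,L_2$. Let $\ev{\cdot}_\xi$ and $\cZ_\xi$ refer to the torus in which the period $L_1e_1$ is replaced by $L_1e_1+\xi e_0$. Then $\cZ_\xi=\Tr\bT^{L_1}\tau$, where $\bT$ acts in direction $1$ and $\tau$ is the unitary translation by $\xi e_0$. Hence $\rho:=\cZ_\xi/\cZ\leq1$.

\begin{lemma}\label{twist}
Let $X$ be a real gauge invariant function of the links in $\{|x_0|\leq r_0/2,\ |x_1|\leq r_1/2\}$. Suppose that $r_0,r_1$ are even multiples of the spacing and that the $J_\mu:=L_\mu/r_\mu\geq4$ are integers.
\begin{enumerate}
\item $|\rho\ev{X}_\xi-\ev X|^2\leq2(1-\rho)\|X\|_\infty^2$.
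\item If $X$ is odd under $\theta_0$ and $\theta_1$, and $\bar X$ is an average of translates of $X$ in direction $2$, then
\[|\rho\ev X_\xi|^2\leq\frac{2(1-\rho)}{J_0(J_1-1)}\,\ev{\bar X^2}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a real function of the slab $|x_1|\leq r_1/2$, and $\hat Y$ the operator obtained by integrating it over the slab. We count lengths in lattice steps. In a common eigenbasis of $\bT$ and $\tau$, with eigenvalues $\lambda_i$ and $\tau_i$,
\[\rho\ev Y_\xi-\ev Y=\cZ^{-1}\sum_i\lambda_i^{L_1-r_1}(\tau_i-1)\hat Y_{ii}.\]
By Cauchy--Schwarz its squared modulus is at most $2(1-\rho)\,\mathsf d$, where $\mathsf d:=\cZ^{-1}\sum_i\lambda_i^{L_1-2r_1}|\hat Y_{ii}|^2$. Adding the off-diagonal terms, we get
\begin{equation}\label{mazur}
\mathsf d\leq\cZ^{-1}\Tr\hat Y^*\bT^{t-r_1}\hat Y\bT^{L_1-t-r_1}=\ev{\theta_1Y\cdot\tau_{te_1}Y}\qquad(r_1\leq t\leq L_1-r_1).
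\end{equation}
With $Y=X$ this proves the first claim.

For the second one, let $Y$ be the average of the $J_0$ translates of $\bar X$ by multiples of $r_0e_0$. Then $\ev Y_\xi=\ev X_\xi$ and $\ev Y=0$. As $Y$ is odd under $\theta_1$, \eqref{mazur} says that $\ev{Y\,\tau_{te_1}Y}\leq-\mathsf d$. The sum of the $J_1$ translates of $Y$ by multiples of $r_1e_1$ has a non-negative square. Hence $(J_1-1)\,\mathsf d\leq\ev{Y^2}$. In the same way, reflection positivity in direction $0$ makes all cross terms in $\ev{Y^2}$ non-positive. So $\ev{Y^2}\leq\ev{\bar X^2}/J_0$.
\end{proof}

\begin{proposition}\label{ward}
Let $\omega$ be a limit state and $\{\mu,\nu\}=\{1,2\}$. There is a limit state $\omega'$ with the following property. Let $O$ be an observable that is odd under $\theta_0$ and $\theta_\mu$, even under $\theta_\nu$, and supported in $\{|x_0|\leq r_0,\ |x_\mu|\leq r_\mu\}$ with $r_0,r_\mu\geq1$. Then, for all sufficiently large $t$,
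\[|\omega(\delta_{0\mu}O)|^2\leq C\,r_0r_\mu\;\omega'(O\cdot\tau_{te_\nu}O),\]
where $C$ is independent of $O$.
\end{proposition}

\begin{proof}
Let $\mu=1$, and let $\Lambda$ run through the regular sequence that defines $\omega$. The Landau symbols refer to $L\to\infty$, after the limit $j\to\infty$ has been taken.
\begin{enumerate}
\item \emph{The rotated frame.}
Define $\vartheta$ by $\tan\vartheta=\ell_1/\ell_0$, so that $\vartheta\sim L^{-3}$. Rotate the frame by $\vartheta$. The new axis $0$ points along the period $\ell_0e_0+\ell_1e_1$. In this frame $\Lambda$ is the twisted torus with
\[L_0=\ell_0/\cos\vartheta,\qquad L_1=\ell_1\cos\vartheta,\qquad L_2=\ell_2,\qquad\xi=L_0\sin^2\vartheta .\]
By continuity we may perturb the $\ell_\mu$, without changing $\omega$, such that $\sin^2\vartheta$ is a dyadic rational. Then the Wilson action in the rotated frame regularizes $\Lambda$ as well. The untwisted tori $\Lambda'$ with sides $L_0,L_1,L_2$ form a regular sequence. After passing to a subsequence they define $\omega'$.

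Let $\ev O_\xi$ be the expectation of $O$, placed in the rotated frame. By Proposition \ref{univ} its continuum limit is the expectation on $\Lambda$ of the rotated observable. Since $O$ is odd, Taylor's formula for the test functions and Proposition \ref{unif} give
\begin{equation}\label{rot}
\ev O_\xi=\vartheta\bigl(\omega(\delta_{01}O)+o(1)\bigr).
\end{equation}

\item \emph{The cost of the twist.}
The lattices $\Lambda$ and $\Lambda'$ have a common sublattice $\tilde\Lambda$ of finite index that is rectangular in the rotated frame. In the original frame $2^i\tilde\Lambda$ is a twisted torus whose sides grow with $i$, and twisting can only lower $\mathsf p$. So $\mathsf p(2^i\tilde\Lambda)\leq\mathsf p_\infty+O(2^{-i})$ in the original regularization, whereas $\mathsf p(2^i\tilde\Lambda)\geq\mathsf p_\infty$ in the rotated one. The difference $\mathsf p(\Lambda)-\mathsf p(2^i\tilde\Lambda)$ has the same continuum limit in both. Letting $i\to\infty$ we obtain
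\[-\log\rho\leq\Xi(L_0,L_1,\ell_2)-\Xi(\ell_0,\ell_1,\ell_2).\]
By the monotonicity and convexity in Lemma \ref{area},
\[\Xi(L_0,L_1,\ell_2)\leq\frac{\Xi(\ell_0,\ell_1,\ell_2)+2(1-\cos\vartheta)\,\Xi(\ell_0,\ell_1/2,\ell_2)}{\cos\vartheta}.\]
The area bound now yields
\begin{equation}\label{rho}
1-\rho\leq C\vartheta^2L^5\leq C/L .
\end{equation}

\item \emph{Replacing $O$ by a bounded function.}
Rescale the rotated axes such that the $L_\mu$ become powers of two. The twist amounts to a certain number of lattice steps. Apply the substitution \eqref{shear}, or its mirror image, in that many layers far away from $O$. This turns the tori with twist $\pm\xi$ into the untwisted torus with a bare action that is modified only in those layers. So Corollary \ref{bdd} applies to all three tori, and we may use the same functions $Y(f)$ for all of them.

Let $m$ be the largest number of factors in $O$. Choose $k$ with $a_k^{-5m}\approx L^{1/4}$. Then (T) holds with a fixed $q_0$, and we take $q$ so large that the errors in all moments below are $O(L^{-4})$. Let $X$ arise from $O$ by replacing each $\cO(f)$ with $Y(f)-\ev{S(f)}_\xi$. By symmetry $\ev{S(f)}_\xi=\ev{S(f)}_{-\xi}$. Hence
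\[\|X\|_\infty=O(L^{1/4}),\qquad\ev X_{\pm\xi}=\ev O_{\pm\xi}+O(L^{-4}).\]
Let $X'$ be the part of $X$ that is odd under $\theta_0$ and $\theta_1$. Both reflections reverse the twist, so
\begin{equation}\label{odd}
\ev{X'}_\xi=\tfrac12\bigl(\ev X_\xi-\ev X_{-\xi}\bigr)=\ev O_\xi+o(\vartheta).
\end{equation}

\item \emph{The variance.}
Let bars denote the average over all integer translations in direction $2$. Then $\ev{\bar X'^2}\leq\ev{\bar X^2}$. In $\ev{\bar X^2}$, the pairs of translates at distance at most $t$ contribute $O(\|X\|_\infty^2/L)=o(1)$.

By Lemma \ref{twist}.1, applied to $Y(f)$ minus a constant, and by \eqref{rho}, we have $\ev{S(f)}_\xi-\ev{S(f)}=o(1)$. So Corollary \ref{bdd} and Proposition \ref{unif} give
\[\ev{X\,\tau_{t'e_2}X}=\ev{O\,\tau_{t'e_2}O}+o(1)\]
uniformly for the distances $t'\geq t$. Since $O$ is even under $\theta_2$, the transfer matrix shows that the last expectation is convex in $t'$ and symmetric about $L_2/2$. So it does not exceed its value at $t$. Altogether,
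\[\ev{\bar X'^2}\leq\omega'(O\,\tau_{te_2}O)+o(1).\]
\end{enumerate}
Now apply Lemma \ref{twist}.2 to $X'$, with $J_0J_1\geq cL^5/r_0r_1$. By \eqref{rho} the powers of $L$ cancel, and
\[|\ev{X'}_\xi|^2\leq C\vartheta^2r_0r_1\bigl(\omega'(O\,\tau_{te_2}O)+o(1)\bigr).\]
Together with \eqref{rot} and \eqref{odd} this is the claim.
\end{proof}

\subsection{Decay of Odd Correlations}

We have to show that the right-hand side in Proposition \ref{ward} tends to zero. No clustering is available, but the proposition itself provides what is needed.

\begin{lemma}\label{decay}
Let $\omega$ be a limit state and $\mu\in\{1,2\}$. If the observable $A$ is odd under $\theta_0$ and even under $\theta_\mu$, then $\omega(A\cdot\tau_{te_\mu}A)\to0$ for $t\to\infty$.
\end{lemma}

\begin{proof}
By reflection positivity in direction $\mu$ there are a number $t_0$ and a finite positive measure $\varrho$ on $[0,\infty)\times\R$ with
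\[\omega(A\cdot\tau_{te_\mu+se_0}A)=\int e^{-(t-t_0)E+isp}\,d\varrho(E,p)\qquad(t\geq t_0,\ s\in\R).\]
Consider the elongated observable $O_t:=A\cdot\tau_{te_\mu}\partial_0A$, where $\partial_0$ generates the translations in direction $0$. As $\omega$ is invariant under the three reflections, $\omega(\delta_{0\mu}O_t)$ depends only on the part of $O_t$ that has the parities required in Proposition \ref{ward}. For this part $r_0=O(1)$ and $r_\mu=O(t)$, and Proposition \ref{unif} bounds the factor involving $\omega'$ uniformly in $t$. Hence $\omega(\delta_{0\mu}O_t)=O(t^{1/2})$.

On the other hand, $\delta_{0\mu}\tau_{te_\mu}=\tau_{te_\mu}(\delta_{0\mu}\pm t\partial_0)$. So
\[\omega(\delta_{0\mu}O_t)=\pm t\,\omega(A\cdot\tau_{te_\mu}\partial_0^2A)+O(1).\]
It follows that $\int p^2e^{-(t-t_0)E}d\varrho\to0$, which means that $p=0$ almost everywhere on $\{E=0\}$. Therefore
\[\lim_{|t|\to\infty}\omega(A\cdot\tau_{te_\mu+se_0}A)=\varrho(\{E=0\})\geq0\]
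for every $s$.

Fix a large $s$ and put $A_J:=J^{-1}\sum_{i=1}^J\tau_{ie_\mu}A$. This observable is odd under $\theta_0$. So reflection positivity in direction $0$ gives $\omega(A_J\cdot\tau_{se_0}A_J)\leq0$. For $J\to\infty$ the left-hand side tends to $\varrho(\{E=0\})$, which must therefore vanish.
\end{proof}

\begin{theorem}\label{inv}
Every limit state is rotation invariant.
\end{theorem}

\begin{proof}
The number $\omega(\delta_{0\mu}O)$ depends only on the part of $O$ that has the parities required in Proposition \ref{ward}. Apply that proposition and let $t\to\infty$. By Lemma \ref{decay} for $\omega'$ and the direction $\nu$, the right-hand side tends to zero. So $\omega\circ\delta_{01}=\omega\circ\delta_{02}=0$. The corresponding rotations generate $SO(3)$.
\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
\begin{enumerate}
\item This follows from Propositions \ref{univ} and \ref{unif}. The tori in question form a regular sequence, so the $\mathfrak S_m$ come from a limit state.

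\item Let $\mathsf k$ be the bounded continuous fundamental solution of $(1-\Delta)^2$ on $\R^3$. Let $F$ be smooth and supported in a product of cubes of side $d\leq\frac18$ with mutual distances at least $3d$. With suitable cutoff functions $\chi_i$,
\[F(x)=\int\prod_i\chi_i(x_i)\,\mathsf k(x_i-y_i)\ \Bigl(\prod_i(1-\Delta_i)^2F\Bigr)(y)\,dy .\]
So Proposition \ref{unif} defines $\mathfrak S_m(F)$ and bounds it by $(Cm/d)^{Cm}$ times the $C^{4m}$-norm of $F$.

Cover the set of non-coinciding points by such products, with $d$ comparable to the minimum of $1$ and the smallest distance, as in Whitney's decomposition. Take a subordinate partition of unity built from a Gevrey bump function. Its derivatives of order at most $4m$ are bounded by $(Cm/d)^{Cm}$. For $F\in{}^0\mathcal S$, Taylor's formula of order $C'm$ at the nearest coinciding point compensates all powers of $d$. A weight $(1+|x|)^{C'm}$ makes the sum over the cubes converge. All constants are at most $(Cm)^{Cm}$, which proves (E0$'$).

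Axioms (E2) and (E3) and the translation invariance hold for every limit state. Rotation invariance is Theorem \ref{inv}.

\item Place $f_1^\lambda$ and $f_2^\lambda$ at the centre of a cube of side $\delta_0$. Let $X_1,X_2$ be the corresponding fields, centred on the torus of side $2\delta_0$. Put $X:=X_1X_2-\ev{X_1X_2}_{2\delta_0}$. In the cumulant expansions of $\ev{X^{(8)}}$ and $\ev{X_i^{(8)}}$ on that torus, every cumulant that occurs involves two different cubes. So these expectations tend to zero with $\lambda$ by Lemma \ref{free}.2.

By Lemma \ref{chess}, the expectations of $X$, $X_1$ and $X_2$ then tend to zero uniformly on all large tori. Now \eqref{short} follows from Lemma \ref{free}.1. A constant field with mean zero would have $\mathfrak S_2=0$.

\item On each torus the laws converge by Proposition \ref{univ}. Since $\Ab$ is compact and metrizable, a subsequence of the limits converges to some measure $\mu$.

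For large $k$ take two adjacent plaquettes of level $k$ near the centre of a cube of side $\delta_0$. Their holonomies, based at a common vertex, depend only on the links in that cube. Let $0\leq\varphi\leq1$ be a continuous conjugation invariant function of this pair. Lemma \ref{chess} gives
\[\int\varphi\,d\mu\leq C\Bigl(\int\varphi\,d\mu_{2\delta_0}\Bigr)^{1/8},\]
where $\mu_{2\delta_0}$ is the continuum limit on the small torus.

The map $\pi$ preserves the Haar measure, and the convergence on the small torus holds in total variation. So the pair has an absolutely continuous law under $\mu_{2\delta_0}$, and hence under $\mu$. Almost every pair generates a dense subgroup of $G$ \cite{Au}. Thus the holonomy centralizer on level $k$ is the centre. As in \cite{F}, a gauge transform in the stabilizer is then constant and central on $\Gamma_k$. This holds for all large $k$. \qedhere
\end{enumerate}
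\end{proof}

\section{Discussion}

Theorem \ref{main} establishes the existence part of the Yang--Mills problem in dimension $2+1$ for the field $\operatorname{tr}F^2$, up to the uniqueness of the vacuum. It also shows that the stratum singled out by the classification of orbit types in \cite{F} has full measure once the dynamics is included.

The infrared questions remain open. We have not proved the cluster property, a mass gap or confinement. Nor have we shown that the limit is independent of the subsequence of volumes, or that scattering is non-trivial. The argument of Section \ref{s:rot} was arranged so as to need none of these properties.

Simple connectivity was used in Lemma \ref{fill}, and semisimplicity in order to exclude linear terms in \eqref{rg}. The dimension is essential in the ultraviolet part, because the number of lattice sites grows only like a power of the inverse effective coupling. In four dimensions it grows exponentially, and large fields can no longer be excluded everywhere at once.

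\end{document}
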